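\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{When is a function the growth of an algebra?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an explicit asymptotic condition which is necessary and sufficient for a function to be equivalent to the growth function of a finitely generated algebra. We also determine how far a submultiplicative function $f$ can be from a growth function: an additive error $f(n)^{\varepsilon}+O(n^2)$ always suffices, and a power of $f$ cannot be avoided. Finally, we show that primitive algebras do not realize all superlinear growth functions up to equivalence, but do realize all of them once multiplicative constants are allowed.
\end{abstract}

\maketitle

\section{Introduction}

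\subsection{Growth functions}
The inverse problem of growth asks for a description of the functions which measure the growth of algebras. Throughout, $F$ is an arbitrary field and algebras are associative and finitely generated. They are unital, except for nil algebras, whose growth is by convention that of their unital hull. If $V\ni1$ is a finite dimensional generating subspace of $A$, the corresponding growth function is
$$\gamma_A(n)=\dim_FV^n.$$
Write $f\preceq g$ if there is $C\in\mathbb N=\{1,2,\dots\}$ with $f(n)\le g(Cn)$ for all $n$. We call $f,g$ \emph{equivalent}, $f\sim g$, if $f\preceq g\preceq f$. The class of $\gamma_A$ does not depend on $V$. Part of the literature uses a coarser relation, which we call \emph{weak equivalence}: $f\approx g$ if $f(n)\le Cg(Cn)$ and $g(n)\le Cf(Cn)$ for some $C$. For unbounded non-decreasing functions, all these inequalities need only be checked for large $n$. We write $f'(n)=f(n)-f(n-1)$.

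Unbounded growth functions are increasing and submultiplicative, that is, $f(m+n)\le f(m)f(n)$. By Bergman's gap theorem (see \cite{KL}) they are linear or at least quadratic. The problem is to find what else is required of them.

\subsection{Former results}
Smoktunowicz and Bartholdi \cite{SB} realized every increasing submultiplicative function up to a polynomial factor. Bell and Zelmanov found a representative for each class of growth functions:

\begin{thm}[{\cite[Theorem~1.1]{BZ}}]\label{BZthm}
Up to equivalence, the growth functions of algebras are the constant functions, the linear functions, and the functions $f$ with $f'(n)\ge n+1$ and $f'(m)\le f'(n)^2$ whenever $n\le m\le2n$.
\end{thm}

These conditions are not invariant under equivalence, so they give no direct test for a given function. Greenfeld showed that submultiplicativity is not such a test either:

\begin{thm}[\cite{G20,Gaps}]\label{Gthm}
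For every subexponential $g$, some increasing submultiplicative $f\succeq g$ is equivalent to no growth function.
\end{thm}

He suggested in both papers that growth functions admit no characterization in asymptotic terms. In the positive direction, he reduced the polynomial factor to a linear one \cite{Gaps}, and recently proved that every increasing submultiplicative $f\succeq n^2$ is \emph{weakly} equivalent to a growth function \cite[Theorem~1.2]{G26}.

Alahmadi, Alsulami, Jain and Zelmanov \cite{AAJZ} conjectured that primitive algebras, and also nil algebras, realize all superlinear growth functions; we follow the formulation in \cite[Conjecture~1.5]{Gaps}. For $\sim$, this was refuted in \cite{Gaps} for \emph{graded} primitive algebras, and the ungraded case was left open. Every increasing submultiplicative function is realized up to a factor $n^2$ by a primitive algebra \cite{Gaps}, and even by a simple one \cite{GLMZ}. It is realized by a nil algebra up to a polynomial factor and an arbitrarily slow distortion of the argument \cite{GZ}. See \cite{GMZ} for prime monomial algebras.

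\subsection{Our aim}
Our main result is that an asymptotic characterization does exist. In particular, it identifies all functions having the property in Theorem~\ref{Gthm}.

\begin{thm}\label{main}
A non-decreasing function $f:\mathbb N\to\mathbb N$ is equivalent to the growth function of an algebra if and only if $f$ is bounded, or $f\sim n$, or there is $K\in\mathbb N$ such that for all $n,q\in\mathbb N$:
\begin{equation}\tag{$*$}\label{star}
f(Kn)-f(n)\ge n^2\quad\text{and}\quad f(qn)-f(n)\le\bigl(f(Kn)-f(n)\bigr)^q.
\end{equation}
\end{thm}

The proof does not use the construction of \cite{BZ}. It also leads to the sharp quantitative form of Theorem~\ref{Gthm}.

\begin{thm}\label{sharp}
\begin{enumerate}
\item Let $f:\mathbb N\to\mathbb N$ be non-decreasing and submultiplicative, and let $\varepsilon>0$. There are a growth function $\gamma$ and $C\in\mathbb N$ such that for all $n$:
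$$f(n)\le\gamma(Cn)\quad\text{and}\quad\gamma(n)\le f(n)+f(n)^\varepsilon+8n^2.$$
\item Let $h:\mathbb N\to\mathbb N$ be non-decreasing, submultiplicative and not polynomially bounded, and let $\omega:\mathbb N\to\mathbb N$ tend to infinity. There is a submultiplicative $f:\mathbb N\to\mathbb N$ with $f'(n)\ge n+1$ and
$$h(\lceil n/\omega(n)\rceil)\le f(n)\le h(n)+(n+1)^2$$
having the following property. If a growth function $\gamma$ and $C\in\mathbb N$ satisfy $f(n)\le\gamma(Cn)$ for all $n$, then for infinitely many $n$:
$$\gamma(n)\ge f(Cn)+f(Cn)^{1/(15C^2)}.$$
\end{enumerate}
\end{thm}

Part (1) refines the weak realization theorem of \cite{G26}. Part (2) shows that $\varepsilon$ cannot be replaced by $o(1)$, and for $h(n)=2^n$ it implies Theorem~\ref{Gthm}. Polynomially bounded $h$ have to be excluded (Remark~\ref{poly}).

Next we turn to the conjecture of \cite{AAJZ}. Its primitive part is false for $\sim$ and true for $\approx$. Its nil part holds in both senses for all sufficiently rapid functions.

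\begin{thm}\label{fine}
\begin{enumerate}
\item Every growth function of an infinite dimensional prime algebra satisfies $\gamma(n)\le2(\gamma(4n)-\gamma(n))^3$. For every subexponential $g$, there is a growth function $\succeq g$ which is not equivalent to that of any prime (in particular, primitive) algebra.
\item Every growth function $f\succeq\exp(n^\alpha)$, where $\alpha>1/2$, is equivalent to that of a nil algebra.
\end{enumerate}
\end{thm}

\begin{thm}\label{weak}
Let $f:\mathbb N\to\mathbb N$ be non-decreasing and submultiplicative, and let $\delta>0$. Then $f$ is weakly equivalent to the growth function of:
\begin{enumerate}
\item a primitive algebra, if $f\succeq n^2$;
\item a simple algebra, if $f\succeq n^{2+\delta}$;
\item a nil algebra, if $f\succeq n^c$ for every $c$, or if $F$ is countable and $f\succeq n^{6+\delta}$.
\end{enumerate}
\end{thm}

We do not settle the nil part of the conjecture for slower functions, and we do not know the best exponent in Theorem~\ref{fine}(1).

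\section{Preliminary results}

Let $\gamma$ be a growth function. Then $\gamma'(m)$ counts the words of length $m$ in a language closed under taking subwords. If $k\le m\le qk$, such a word is covered by $q$ subwords of length $k$ in fixed positions, so $\gamma'(m)\le\gamma'(k)^q$ (see \cite{BZ,G20}). Choosing $k\in(a,2a]$ with $\gamma'(k)$ minimal, we get for $a\ge1$ and $q\ge2$:
\begin{equation}\label{basic}
\gamma(qa)-\gamma(2a)\le qa\left(\frac{\gamma(2a)-\gamma(a)}{a}\right)^q.
\end{equation}
By Bergman's theorem \cite[Chapter~2]{KL}, either $\gamma$ is bounded, or $\gamma\sim n$, or $\gamma'(n)\ge n+1$ for all $n$. The following is a sharpened form of the obstruction used in \cite{G20}.

\begin{prop}\label{necessary}
If a non-decreasing $f$ is equivalent to a growth function $\gamma$ with $\gamma'(n)\ge n+1$ for all $n$, then $f$ satisfies \eqref{star}.
\end{prop}

\begin{proof}
Take $C\ge4$ with $f(n)\le\gamma(Cn)$ and $\gamma(n)\le f(Cn)$ for all $n$. Put $K=2C^2$, $a=Cn$ and $\Delta=f(Kn)-f(n)$. Then $\Delta\ge\gamma(2a)-\gamma(a)\ge a^2\ge16n^2$. For $q\ge2$, the inequalities $f(qn)\le\gamma(qa)$, $\gamma(2a)\le f(Kn)$ and \eqref{basic} give
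$$f(qn)-f(n)\le\gamma(qa)-\gamma(2a)+\Delta\le qa^{1-q}\Delta^q+\Delta\le\tfrac12\Delta^q+\Delta\le\Delta^q.$$
The case $q=1$ is trivial.
\end{proof}

As in \cite{BZ}, we use words in $x,y$ in which $y$ is sparse. The \emph{gap} of a word is the least number of $x$'s between two consecutive $y$'s, and is $\infty$ if $y$ occurs at most once. A word of length at most $n$ has gap $\infty$ or at most $n-2$. Let:
\begin{itemize}
\item $T(d,n)$ be the number of words of length at most $n$ and gap at least $d$;
\item $T^+(d,n)$ be the number of words of length exactly $n$ and gap greater than $d$.
\end{itemize}
Appending $x$ shows that $T^+(d,n)$ is non-decreasing in $n$.

\begin{lem}\label{blocks}
If $0\le d\le n-2$, then $T^+(d,4qn)\ge T(d,n)^q$ for all $q\in\mathbb N$.
\end{lem}

\begin{proof}
Given a word $w$ counted by $T(d,n)$, replace each $y$ by $yx$ to obtain $\tilde w$. Form the block $\tilde wx^nyx^j$, with $j$ chosen to make its length $4n$. Since $|\tilde w|\le2n$, we have $j\ge n-1>d$. The block determines $w$, by locating its last $y$, and any concatenation of $q$ blocks has gap greater than $d$.
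\end{proof}

\section{A construction of a graded algebra}\label{greedy}

\subsection{The ambient algebra}
Let $N=\bigoplus_{j\ge0}N_j$ be an infinite dimensional graded algebra with $N_0=F$, generated by $N_1$. For Theorems~\ref{main} and~\ref{sharp} only $N=F[x]$ is needed. Put $\gamma_N(n)=\sum_{j\le n}\dim N_j$ and $\nu(n)=\max_{j\le n}\dim N_j$.

Fix a homogeneous basis $\mathcal B\ni1$ of $N$ and an element $x_j\in\mathcal B$ of each degree $j\ge0$. Let $R$ be the free product $N*F[y]$ modulo the relations $yby=0$ for $b\in\mathcal B\setminus\{x_0,x_1,\dots\}$. It has a basis of \emph{monomials}
$$b_0yb_1y\cdots yb_s\qquad(s\ge0,\ \ b_0,b_s\in\mathcal B,\ \ b_1,\dots,b_{s-1}\in\{x_0,x_1,\dots\}).$$
The length and gap of such a monomial are those of its \emph{shape} $x^{\deg b_0}y\cdots yx^{\deg b_s}$. Each word of length at most $n$ is the shape of at least one and at most $\nu(n)^2$ monomials. Multiplying a monomial on either side by an element of $N_1+Fy$ gives a combination of longer monomials whose gaps are no larger.

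\subsection{Choosing the monomials}
Let $f:\mathbb N\to\mathbb N$ be non-decreasing, and suppose $r\in\mathbb N$ satisfies $f(m)\le2^{8rm}$ for all $m$. We insert monomials in the exact amounts prescribed by the increments of $f$, as was done for polynomially bounded functions in \cite[Section~3.2]{G26}. Here they are chosen greedily among all lengths up to a given bound.

Order the monomials by decreasing gap, then by increasing length, and break the remaining ties arbitrarily. Put $L_0=\emptyset$ and $f(0)=0$. At step $m$, form $L_m$ by adding to $L_{m-1}$ the first $f(m)-f(m-1)$ monomials of length at most $8rm$ which are not yet chosen. There are enough of them, and $|L_m|=f(m)$. Let $L=\bigcup_mL_m$.

If $w\in L$, then every shorter monomial whose gap is at least that of $w$ precedes $w$, and so lies in $L$. Hence the monomials outside $L$ span an ideal of $R$. Let $A$ be the quotient. With respect to $F+N_1+Fy$, the number $\gamma_A(n)$ counts the monomials in $L$ of length at most $n$.

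\begin{prop}\label{estimate}
Let $\theta(n)=\sup_{q\in\mathbb N}(f(qn)-f(n))^{1/q}$. Then for all $n$:
$$f(n)\le\gamma_A(8rn)\quad\text{and}\quad\gamma_A(n)\le f(n)+2\gamma_N(n)^2+\nu(n)^2\theta(n)^{1/r}.$$
\end{prop}

\begin{proof}
The set $L_n$ gives the first inequality. For the second, $|L_n|=f(n)$, and at most $2\gamma_N(n)^2$ monomials of length at most $n$ have infinite gap. It remains to count the monomials in $L\setminus L_n$ of length at most $n$ and finite gap. Suppose there are some, and let $d\le n-2$ be their least gap. Their number is at most $\nu(n)^2T(d,n)$.

A monomial of gap $d$ was chosen at some step $m>n$. All monomials of length $8rm$ and gap greater than $d$ precede it, so they lie in $L_m$. They are too long to lie in $L_n$. Put $q=\lceil m/n\rceil$, so that $m\le qn\le2m$. By Lemma~\ref{blocks}:
$$T(d,n)^{rq}\le T^+(d,8rm)\le f(m)-f(n)\le f(qn)-f(n)\le\theta(n)^q.$$
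Thus $T(d,n)\le\theta(n)^{1/r}$.
\end{proof}

We write $N_+$ and $A_+$ for the parts of positive degree.

\begin{prop}\label{nil}
If $N_+$ is nil and $f$ is subexponential, then $A_+$ is nil.
\end{prop}

\begin{proof}
Fix $d<\infty$. If a monomial of gap at most $d$ is chosen at step $m$, then $T^+(d,8rm)\le f(m)$. The left side grows exponentially in $m$ by Lemma~\ref{blocks}. So $L$ contains only finitely many monomials of gap at most $d$.

Since $N_+$ is nil, every element of $A_+$ has a power $a$ in the ideal generated by $y$. Write $a$ as a combination of monomials containing $y$, of lengths at most $\ell$. For $k\ge2$, the element $a^k$ is a combination of monomials of length at least $k$ and gap at most $2\ell$. Hence $a^k=0$ for large $k$.
\end{proof}

\section{A submultiplicative function far from all growth functions}

Let $h,\omega$ be as in Theorem~\ref{sharp}(2). As in \cite{G20}, our function will almost stop growing on long intervals. We produce these intervals by a change of variable in $h$.

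For each $c\ge1$ there are infinitely many $n$ with $h(2n)\ge2h(n)$ and $h(n)\ge n^c$. Otherwise $h(2n)\le\max\{2h(n),n^{2c}\}$ for all large $n$, and $h$ would be polynomially bounded. We can therefore set $n_0=1$ and choose $n_k$, for $k\ge1$, such that:
\begin{itemize}
\item $n_k\ge\max\{2n_{k-1},k!\}$, and $\omega(n)\ge k!$ for all $n\ge n_k$;
\item $h(2n_k)\ge2h(n_k)$ and $h(n_k)\ge n_k^{2k}$.
\end{itemize}
Put $M_k=k!\,n_k$ and define:
\begin{gather*}
\sigma(n)=\min\Bigl\{\sum_{k\ge0}c_kn_k\ :\ c_k\in\mathbb Z_{\ge0},\ \sum_{k\ge0}c_kM_k\ge n\Bigr\},\\
f(n)=h(\sigma(n))+(n+1)^2.
\end{gather*}

\begin{prop}\label{far}
The function $f$ has all the properties stated in Theorem~\ref{sharp}(2).
\end{prop}

\begin{proof}
The function $\sigma$ is non-decreasing and subadditive, and $\sigma(n)\le n$. So $f$ is a sum of two submultiplicative functions, and is submultiplicative. Also $f'(n)\ge n+1$ and $f(n)\le h(n)+(n+1)^2$. According to whether a minimizing sum involves an index greater than $k$, we see that $\sigma(n)\ge\min\{n_{k+1},n/k!\}$ for every $k\ge0$. Taking $n_k\le n\le n_{k+1}$ gives $\sigma(n)\ge n/\omega(n)$, and hence the lower bound on $f$. The same inequality gives
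$$\sigma(n)=n_k\ \text{ for }M_k/k\le n\le M_k,\qquad\sigma(2M_k)\ge2n_k.$$

Now suppose that $f(n)\le\gamma(Cn)$ for all $n$. Let $k$ be large and put
$$M=M_k,\qquad H=h(n_k)\ge M^k,\qquad a=C\lfloor M/(2C^2)\rfloor,\qquad q=5C^2.$$
Then $a/C\ge M/k$, $2Ca\le M$ and $qa\ge2CM$. Consequently
$$\gamma(a)\ge f(a/C)>H,\qquad\gamma(qa)\ge f(2M)\ge2H.$$
Let $E=\gamma(2a)-H\ge1$. By \eqref{basic}:
$$H\le\gamma(qa)-H\le E+qaE^q\le2qME^q.$$
Since $M\le H^{1/k}$, we get $E\ge H^{1/(2q)}$ for large $k$. On the other hand, $f(2Ca)\le H+(M+1)^2\le2H$. Thus for all large $k$:
$$\gamma(2a)-f(2Ca)\ge H^{1/(2q)}-(M+1)^2\ge(2H)^{1/(3q)}\ge f(2Ca)^{1/(3q)}.$$
This is the required inequality at $n=2a$.
\end{proof}

\section{An obstruction for prime algebras}

Let $A$ be an infinite dimensional prime algebra with generating subspace $V\ni1$. It has no non-zero finite dimensional right ideal, since the right annihilator of one would be an ideal of finite codimension, hence non-zero. For a finite dimensional subspace $Y$ put
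$$\partial_lY=\dim VY-\dim Y,\qquad\partial_rY=\dim YV-\dim Y.$$
Thus $\partial_rY\ge1$ if $Y\ne0$.

The \emph{cut} of $Y$ by $c\in A$ is the subspace $Y'=\{y\in Y:cy=0\}$, of codimension $\dim cY$. Left multiplication by $c$ maps $YV$ onto $cYV$ and kills $Y'V$. Therefore $\partial_rY\ge\partial_rY'+\partial_r(cY)$, and every proper cut strictly decreases $\partial_r$.

\begin{lem}\label{iso}
If $\partial_lY,\partial_rY\le p$ and $\dim bY\le\rho$ for some $0\ne b\in A$, then $\dim Y\le(\rho+p^2)\,\partial_rY$.
\end{lem}

\begin{proof}
We use induction on $\dim Y$, and may assume $Y\ne0$. Let
$$S=\{s\in A:\dim sY\le\rho\},\qquad Y_j=\{y\in Y:SV^jy=0\}.$$
If $Y_1=Y$, then $S$ is the left annihilator of $Y$ and $SV\subseteq S$. So $S$ is a non-zero ideal annihilating $Y$, contradicting primeness. Hence $Y_1\ne Y$. Let $j\ge1$ be minimal with $Y_j=Y_{j+1}$. Every inclusion in $Y\supsetneq Y_1\supsetneq\dots\supsetneq Y_j$ is obtained by one or more proper cuts, so $j\le p$.

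For $c\in A$ and $v\in V$ we have $\dim cvY\le\dim cVY\le\dim cY+p$. Hence $\dim sv_1\cdots v_jY\le\rho+p^2$ for $s\in S$ and $v_i\in V$. The space $Y_j$ is obtained from $Y$ by at most $\partial_rY-\partial_rY_j$ proper cuts by such products, so
$$\dim Y-\dim Y_j\le(\rho+p^2)(\partial_rY-\partial_rY_j).$$
Finally, $Y_j=Y_{j+1}$ gives $VY_j\cap Y=Y_j$. Thus $VY_j/Y_j$ embeds in $VY/Y$, and $\partial_lY_j\le p$. Applying the induction hypothesis to $Y_j$ completes the proof.
\end{proof}

\begin{prop}\label{prime}
We have $\gamma_A(n)\le2\Delta^3$, where $\Delta=\gamma_A(4n)-\gamma_A(n)$.
\end{prop}

\begin{proof}
Consider the following subspaces of $V^{2n}$:
$$I=\{a\in A:aV^{2n+1}\subseteq V^{2n}\},\qquad H=\{a\in A:aV^{2n}\subseteq V^{2n}\}.$$
We have $IV\subseteq H$. Also $HV^{2n+1}\subseteq V^{2n+1}$, so $IH\subseteq I$. It follows that $I^{k+1}\subseteq I^{k+1}V\subseteq I^k$ for all $k\ge1$. The powers of $I$ therefore stabilize at a finite dimensional right ideal, which must be zero. Hence $bI=0$ for some $b\ne0$: take $b$ in the last non-zero power of $I$, or $b=1$ if $I=0$.

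Write $V^{2n+1}=V^n\oplus W$. An element $a\in V^n$ lies in $I$ exactly when the map $W\to V^{3n+1}/V^{2n}$, $w\mapsto aw$, is zero. Both spaces have dimension at most $\Delta$. So $I\cap V^n$ has codimension at most $\Delta^2$ in $V^n$, and $\dim bV^n\le\Delta^2$. Now apply Lemma~\ref{iso} with $Y=V^n$, $p=\Delta$ and $\rho=\Delta^2$.
\end{proof}

\section{Constructions of primitive and simple algebras}

In this section $f:\mathbb N\to\mathbb N$ is non-decreasing and submultiplicative, and implied constants are independent of $n$. In both constructions the main contribution to $\gamma_A(n)$ comes from matrices of size about $\sqrt{f(n)}$.

\subsection{Primitive algebras}
We use the classical device of adjoining an operator of rank one.

\begin{prop}\label{primitive}
If $f(n)\ge n^2$ for all $n$, then $f\approx\gamma_A$ for a primitive algebra $A$.
\end{prop}

\begin{proof}
Put $g=\sqrt f$ and $a_j=1+\lfloor4^{-j}(g(4^j)-g(4^{j-1}))\rfloor$ for $j\ge1$. Then $a_j\le f(4^j)$ and
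\begin{equation}\label{sum}
g(4^J)-g(1)\le\sum_{j\le J}4^ja_j\le3g(4^J).
\end{equation}
Fix an integer $\lambda\ge8$ with $2^\lambda\ge f(1)$ and let $\ell_j=4^j\lambda$, so that $a_j\le2^{\ell_j}$. Let $U_j$ consist of $a_j$ words of length $\ell_j$ with the largest possible gaps. Let $\Omega$ be the set of all words
$$x^{\ell_j}ux^{\ell_j}ux^{\ell_j}\qquad(j\ge1,\ u\in U_j);$$
we call $j$ the \emph{level} of such a word.

Let $\varphi$ be the linear functional on $B=F\langle x,y\rangle$ which is $1$ on $\Omega$ and $0$ on all other words. Consider the left $B$-module $M=B/\{b:\varphi(Bb)=0\}$ and the operator $e(\bar b)=\varphi(b)\bar1$ on it. Let $A\subseteq\operatorname{End}_FM$ be generated by $x,y,e$. If $\bar b\ne0$, then $ec\bar b=\bar1$ for some $c\in B$. So $M$ is a faithful simple $A$-module, and $A$ is primitive.

Let $\mu_1(n)$ and $\mu_2(n)$ be the dimensions of the spans of the vectors $\bar w\in M$ and of the functionals $\varphi(w\,\cdot)\in M^*$, respectively, over all words $w$ of length at most $n$. Let $\kappa(n)$ count the subwords of length at most $n$ of words in $\Omega$; all other words act as zero. For words $v,w$ we have $ewe=\varphi(w)e$, and $vew$ is the operator $\bar v\otimes\varphi(w\,\cdot)$. Hence
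$$\mu_1(n)\mu_2(n)\le\gamma_A(2n+1),\qquad\gamma_A(n)\le\mu_1(n)\mu_2(n)+\kappa(n).$$

\emph{Lower bound.} Index rows and columns by the triples $(j,u,i)$ with $j\le J$, $u\in U_j$ and $0\le i\le\ell_j$, and consider the matrix with entries
$$\varphi\bigl(x^{\ell_j}ux^i\cdot x^{\ell_{j'}-i'}u'x^{\ell_{j'}}\bigr).$$
Put $\ell=\max\{\ell_j,\ell_{j'}\}$. If $j\ne j'$, the product has length in $[2\ell,4\ell]$, so it is not in $\Omega$. If $j=j'$, its length is in $[4\ell,6\ell]$, and it lies in $\Omega$ exactly when $i=i'$ and $u=u'$. So this is an identity matrix. By \eqref{sum}, both $\mu_1(3\ell_J)$ and $\mu_2(3\ell_J)$ are at least $g(4^J)-g(1)$. Thus $f(4^J)\le4\gamma_A(7\ell_J)$ for large $J$, and $f(n)\le4\gamma_A(28\lambda n)$ for large $n$.

\emph{Upper bound.} If $\bar w\ne0$, then $w$ is a suffix of a word in $\Omega$. At levels with $4^j>n$, suffixes of length at most $n$ are powers of $x$. So $\mu_1(n)\le n+1+\sum_{4^j\le n}5\ell_ja_j=O(g(n))$, and likewise $\mu_2(n)=O(g(n))$.

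Levels with $4^j\le n$ contribute $O(\sum_{4^j\le n}a_j\ell_j^2)=O(ng(n))$ to $\kappa(n)$, and words of infinite gap contribute $O(n^2)$. If any subwords remain, let $d\le n-2$ be their least gap, attained at a level $j$ with $4^j>n$. Since $\ell_j>n$, some $u\in U_j$ has gap at most $d$. Thus $U_j$ contains all words of length $\ell_j$ and gap greater than $d$. For $q=\lceil4^j/n\rceil$ we have $4qn\le\ell_j$, and Lemma~\ref{blocks} gives
$$T(d,n)^q\le T^+(d,\ell_j)\le a_j\le f(4^j)\le f(n)^q.$$
So at most $f(n)$ subwords remain, and $\gamma_A(n)=O(f(n))$.
\end{proof}

\subsection{Simple algebras}
Assume that $f$ is subexponential and $f(n)\ge n^{2+\delta}$ for all $n$. Nekrashevych \cite{Nek} obtained simple algebras from minimal groupoids, and bounded their growth by counting balls in labeled graphs. We apply this idea to a tree designed for $f$, and give direct proofs.

Fix an integer $\lambda$ with $0<9/\lambda\le\delta/(2+\delta)$ and put
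$$m_k=\min\{n:f(n)\ge4^k\},\qquad u_k=\lfloor\log_2(\lambda m_k/k)\rfloor.$$
We have $m_k\le2^k$, and $m_k/k\to\infty$ since $f$ is subexponential. So $u_k\to\infty$, and there is $k_0\ge1$ such that $0\le u_k\le k-2$ for $k\ge k_0$.

In our trees each vertex has at most one $0$-child and at most one $1$-child, and isomorphisms preserve these relations. We define finite rooted trees $W_v$, each with a distinguished leaf called its \emph{tip}. Write $W_v[X,Y]$ for the tree obtained by attaching the roots of $X$ and $Y$ (either may be empty) as the $0$-child and the $1$-child of the tip of $W_v$. Let $W_0$ be a single vertex, and recursively put:
\begin{itemize}
\item $G(u,0)=\emptyset$ and $G(u,D+1)=W_u[G(u,D),G(u,D)]$;
\item $G_k=G(u_k,k-u_k)$ for $k\ge k_0$;
\item $W_{v+1}=W_v[W_v,G_k]$ if $v=2k$ with $k\ge k_0$, and $W_{v+1}=W_v[W_v,\emptyset]$ otherwise. The tip of $W_{v+1}$ is that of the lower (attached) copy of $W_v$.
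\end{itemize}
Thus $G(u,D)$ consists of $2^D-1$ copies of $W_u$, arranged in $D$ \emph{layers}. The path from the root to the tip of $W_v$, its \emph{spine}, has $2^v$ vertices. By induction,
$$|W_v|\le2^v\Bigl(1+\sum_{k\ge1}\frac{2^{k+1}}{2^{2k+1}}\Bigr)=2^{v+1},\qquad|G(u,D)|\le2^{u+D+1}.$$

Let $\Gamma=\bigcup_vW_v$, where $W_v$ is identified with its lower copy in $W_{v+1}$. Each vertex of $\Gamma$ has a parent and finitely many descendants. For every $s$, unfolding the recursion partitions $\Gamma$ into \emph{$s$-pieces}: copies of $W_s$, and copies of those $G_k$ with $u_k<s\le2k$. An edge between two pieces joins the tip of a copy of $W_s$ to the root of the other piece, and pieces $G_k$ are attached only as $1$-children. The \emph{$n$-type} of a vertex is the isomorphism class of the ball of radius $n$ around it, with its center marked.

\begin{lem}\label{tree}
For any $n$-type occurring in $\Gamma$, all vertices lie within bounded distance of vertices of that type. Any two distinct vertices have different $n$-types for large $n$.
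\end{lem}

\begin{proof}
A given ball lies in some $W_v\subset\Gamma$ and avoids its root. Choose $k\ge k_0$ with $u_k\ge v$ and let $s=2k+1$. Every $s$-piece $W_s$ contains a copy of $G_k$. In the last layer of that copy there is a vertex which, with its descendants in $\Gamma$, forms a copy of $W_v$. So the given type occurs in every $s$-piece $W_s$. Every other $s$-piece is adjacent to one of these, and the $s$-pieces have bounded size because $u_j\to\infty$. This proves the first claim.

If $z,z'$ have the same $n$-type for all $n$, then an automorphism $\psi$ of $\Gamma$ takes $z$ to $z'$. Let $o$ be a common ancestor of $z$ and $z'$. Then $o$ and $\psi(o)$ are ancestors of $z'$ with equally many descendants, so $\psi(o)=o$. An automorphism fixing a vertex fixes its neighbors, so $\psi$ is trivial and $z=z'$.
\end{proof}

Consider the vector space whose basis is the vertex set of $\Gamma$. For $i=0,1$, let $\tau_i$ send each vertex to its $i$-child, and let $\tau_i^*$ send each $i$-child to its parent; these operators are zero where undefined. Let $A$ be the unital algebra they generate. For a word $w$ in the generators, let $w^*$ describe the reverse walk. Then $w^*w$ is the projection onto the vertices at which $w$ is defined. The $n$-type of a vertex is determined by which words of length at most $n$ are defined at it. So the projection $\chi_P$ onto the vertices of a given $n$-type $P$ is a product of elements $w^*w$ and $1-w^*w$, and lies in $A$.

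\begin{prop}\label{simple}
The algebra $A$ is simple, and $\gamma_A\approx f$.
\end{prop}

\begin{proof}
\emph{Simplicity.} Let $a\ne0$ be a combination of words of length at most $n$. Choose vertices $z,z'$ such that $z'$ has a coefficient $c\ne0$ in $az$, and a word $w$ of length at most $n$ with $wz=z'$. By Lemma~\ref{tree}, for some $m$ the vertices within distance $n$ of $z$ have pairwise distinct $m$-types. Let $P$ be the $(m+n)$-type of $z$, and $Q$ the $m$-type of $z'$. Evaluating at a vertex of type $P$ shows that $w^*\chi_Qa\chi_P=c\chi_P$, so $\chi_P\in AaA$. By Lemma~\ref{tree} again, there are words $w_1,\dots,w_l$ such that every vertex is taken by one of them to a vertex of type $P$. Then $\prod_i(1-w_i^*\chi_Pw_i)=0$, whence $1\in AaA$.

\emph{Lower bound.} Distinct words labeling geodesics of $\Gamma$ are linearly independent in $A$, since those defined at a given vertex take it to distinct vertices. Write $G_k=W_{u_k}[X,Y]$. The spines of the copies of $W_{u_k}$ forming $X$ contain at least $2^{k-2}$ vertices, and the same holds for $Y$. All these vertices are within distance $k2^{u_k}\le\lambda m_k$ of the vertex to which $X$ and $Y$ are attached. The geodesics from the former vertices to the latter have distinct labels, so $\gamma_A(2\lambda m_k)\ge4^{k-2}$. Given a large $n$, take $k$ maximal with $m_k\le n$. Then $f(n)<4^{k+1}\le64\gamma_A(2\lambda n)$.

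\emph{Upper bound.} Every word of length at most $n$ is a sum of operators $w\chi_P$, where $P$ is an $n$-type and $w$ labels the geodesic from the center of $P$ to one of its vertices. Hence $\gamma_A(n)\le\sum_P|P|$. For a finite tree $Z$, the types of balls contained in subtrees isomorphic to $Z$ contribute at most $|Z|^2$ to this sum.

Choose $s$ with $2n+2\le2^s<4n+4$. A ball of radius $n$ cannot contain both the root and the tip of a copy of $W_s$. So it lies in a subtree $W_s[X,Y]$, where $X\in\{\emptyset,W_s\}$ and $Y$ is $\emptyset$, $W_s$, or some $G_k$ with $u_k<s$. There are three cases.
\begin{itemize}
\item The trees with $Y\in\{\emptyset,W_s\}$ contribute $O(n^2)$.
\item If $Y=G_k$ and $m_k\le n$, then $4^k\le f(n)$. Each such $k$ contributes $O(4^k+n^2)$, for a total of $O(f(n)+n^2\log f(n))$.
\item If $Y=G_k$ and $m_k>n$, then $4^k\le f(m_k)\le f(n)^{2m_k/n}$. Therefore
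$$\frac n{2^{u_k}}\le\frac{2nk}{\lambda m_k}\le t,\qquad\text{where }t=\frac2\lambda\log_2f(n).$$
The ball then meets at most $2t+2$ layers of $G_k$, and these are consecutive. So it lies in a subtree $G(u,D)$ or $W_s[X,G(u,D)]$ with $u<s$ and $D\le2t+2$. Up to isomorphism there are $O(s(t+1))$ such trees, each of size $O(4^tn)$. As $16^t=f(n)^{8/\lambda}$, they contribute $O(n^2f(n)^{9/\lambda})$.
\end{itemize}
Since $n^2\le f(n)^{2/(2+\delta)}$, the choice of $\lambda$ gives $\gamma_A(n)=O(f(n))$.
\end{proof}

\section{Proofs of Theorems \ref{main}--\ref{weak}}

\begin{proof}[Proof of Theorem \ref{main}]
Necessity follows from Bergman's theorem and Proposition~\ref{necessary}. Conversely, bounded and linear functions are realized by $F\times\dots\times F$ and $F[x]$. Suppose that $f$ satisfies \eqref{star}; we may increase $K$ so that $K\ge3$. Taking $n=1$ shows that $f$ is exponentially bounded, so Section~\ref{greedy} applies with $N=F[x]$ and a suitable $r$. Here $\nu=1$, $\gamma_N(n)=n+1$ and $\theta(n)\le f(Kn)-f(n)$. By Proposition~\ref{estimate}, $f\preceq\gamma_A$ and
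$$\gamma_A(n)\le f(Kn)+8n^2\le f(Kn)+(Kn)^2\le f(K^2n).$$
Hence $\gamma_A\sim f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
For submultiplicative $f$ we have $\theta(n)\le f(n)$. So (1) is Proposition~\ref{estimate} with $N=F[x]$ and a large $r\ge1/\varepsilon$. Part (2) is Proposition~\ref{far}.
\end{proof}

\begin{rem}\label{poly}
Every polynomially bounded $f$ with $f'(n)\ge n+1$ is equivalent to a growth function.
\end{rem}

\begin{proof}
Let $f(m)\le m^c$ for $m\ge2$. For a large $K\ge c$ we have $f(Kn)-f(n)\ge2^cn^2$. Then \eqref{star} is clear for $q\le K$. For $q>K$ it follows from $(qn)^c\le(2^cn)^q$.
\end{proof}

For the remaining theorems we use the following known examples. There is an infinite dimensional graded algebra $N$ as in Section~\ref{greedy}, with $N_+$ nil, in each of these cases:
\begin{enumerate}
\item[(a)] $F$ is countable, and $\gamma_N(n)=O(n^{3+\eta})$ for every $\eta>0$ \cite{LSY};
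\item[(b)] $F$ is arbitrary, $\psi$ is any prescribed increasing subexponential function which eventually exceeds every polynomial, and $\gamma_N(n)\le C\psi(Cn)$ for some $C$ \cite{BY}.
\end{enumerate}
By Fekete's lemma, a non-decreasing submultiplicative function is either subexponential or equivalent to $2^n$. Exponential growth is attained over every field by Golod's nil algebras (\cite{Golod}; see \cite{Ershov}) and by Leavitt's simple algebra of module type $(1,2)$ \cite{Leavitt}. So in the statements on nil and simple algebras we may assume that $f$ is subexponential.

\begin{proof}[Proof of Theorem \ref{fine}]
(1) The inequality is Proposition~\ref{prime}. If $f$ is equivalent to such a $\gamma$, with constant $C$, then for $K=4C^2$ and all $n$:
\begin{equation}\label{primef}
f(n)\le\gamma(Cn)\le2(\gamma(4Cn)-\gamma(Cn))^3\le2(f(Kn)-f(n))^3.
\end{equation}
Choose $0=n_1<n_2<\cdots$ such that $2^{m/k!}\ge\max\{g(m),m+1\}$ whenever $k\ge2$ and $m\ge n_k$. Define $f$ by $f(0)=1$ and $f'(m)=2^{\lceil m/k!\rceil}$ for $n_k<m\le n_{k+1}$. Then $f\succeq g$, and $f$ is equivalent to a growth function by Theorem~\ref{BZthm}. For $k\ge2$ put $p_k=2^{n_k/k!}>n_k$. For any fixed $K$:
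$$f(n_k)\ge p_k^k,\qquad f(Kn_k)-f(n_k)\le2Kn_kp_k^K\le2Kp_k^{K+1}.$$
So \eqref{primef} fails at $n=n_k$ for large $k$.

(2) The function $f$ satisfies \eqref{star}; put $\Delta(n)=f(Kn)-f(n)$. Choose $0<\beta<1$ with $(1+\beta)\alpha>1$, and let $q=\lceil n^\beta\rceil$. Since $f(n)\le f(1)^n$ and $f\succeq\exp(n^\alpha)$, we have $f(qn)-f(n)\ge\exp(n)$ for large $n$. By \eqref{star}, $\Delta(n)\ge\exp(n^{1-\beta}/2)$ for large $n$. By (b) there is thus $N$ with $N_+$ nil and $\gamma_N(n)^2=o(\Delta(n)^{1/2})$. Apply Section~\ref{greedy} with a large $r\ge2$. As $\nu\le\gamma_N$ and $\theta\le\Delta$, Proposition~\ref{estimate} gives $f\preceq\gamma_A$ and $\gamma_A(n)\le f(n)+\Delta(n)=f(Kn)$ for large $n$. By Proposition~\ref{nil}, $A_+$ is nil.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weak}]
After replacing $f(n)$ by $f(Cn)$, parts (1) and (2) are Propositions~\ref{primitive} and~\ref{simple}. For (3), use (a), or (b) with $\psi(n)=\lceil f(n)^{1/4}\rceil+n$. In either case we obtain $N$ with $N_+$ nil and $\gamma_N(n)^2=O(f(Cn)^{1-1/r})$, for some $C$ and all large $r$. Since $\theta\le f$, Proposition~\ref{estimate} gives $f\preceq\gamma_A$ and $\gamma_A(n)=O(f(Cn))$. By Proposition~\ref{nil}, $A_+$ is nil.
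\end{proof}

\end{document}
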